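# The upper bound in Kashaev's volume conjecture for alternating and fibered links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exponential growth rate of the Kashaev invariant of a hyperbolic alternating, fibered or homogeneous link is at most the volume of its complement. This is the upper half of Kashaev's volume conjecture for these links, with the sharp constant.

## 1. Introduction

Let $\langle L\rangle_N$ be the Kashaev invariant of a link $L\subset S^3$. It equals the normalized $N$-colored Jones polynomial at $e^{2\pi i/N}$ [MM]. Kashaev [K2] conjectured that for hyperbolic $L$,
$$\lim_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|=\operatorname{Vol}(L),$$
where $\operatorname{Vol}(L)$ is the volume of $S^3\setminus L$. Write $v_3$ and $v_8$ for the volumes of the regular ideal tetrahedron and octahedron.

**Previous results.** The conjecture has been verified by asymptotic analysis of explicit formulas. The known cases include hyperbolic knots with at most seven crossings (Ekholm for $4_1$, then [O1, OY, O2]) and special families such as Whitehead chains [V] and twist and double twist knots [CZ, Mu].

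Outside such families, the best upper bound I know is that of Garoufalidis and Lê [GL]. For a knot with $c$ crossings, the upper limit is at most $v_8(c-2)$. This can exceed the volume by an arbitrarily large factor, even for alternating knots.

For the related Turaev–Viro invariants, Detcherry and Kalfagianni [DK] bounded the growth rate by about $8.4\cdot10^9$ times the Gromov norm. Sharp results there also concern special families, such as fundamental shadow links and some of their fillings [BDKY, S, MWYY].

**New results.** Call an oriented link *admissible* if it has a connected Seifert surface whose complement is a handlebody and whose Seifert matrix has nonzero determinant.

**Theorem A.** *Every admissible hyperbolic link satisfies*
$$\limsup_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|\le \operatorname{Vol}(L).$$

Fibered links are admissible. So are non-split alternating links [Cw, Ms] and, more generally, non-split homogeneous links [Cm], which include the non-split positive links. Indeed, Seifert's algorithm gives a surface with handlebody complement, and for these links its first Betti number is the breadth of the Alexander polynomial.

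**Corollary.** *Every alternating knot $K$ satisfies $\limsup\frac{2\pi}{N}\log|\langle K\rangle_N|\le v_3\|S^3\setminus K\|$.*

To deduce this, write $K$ as a connected sum of hyperbolic alternating knots and torus knots [Me]. The invariant is multiplicative, the Gromov norm is additive, and torus knots have growth rate zero [KT].

The proof also answers a question of Francaviglia, Frigerio and Martelli [FFM]. The analogue for integral singular cycles was proved in [FLPS].

**Theorem B.** *For a closed hyperbolic 3-manifold $W$, the infimum over triangulated finite covers of the number of tetrahedra divided by the degree is $\operatorname{Vol}(W)/v_3$.*

We do not prove the lower bound in Kashaev's conjecture, nor the upper bound for non-admissible links.

**Method.** The key idea of [DK] is that positivity makes a quantum invariant increase under drilling. One may therefore drill until an economical triangulation exists, and then bound each tetrahedron separately. We apply this idea in covers of large degree, where the amount drilled per sheet is negligible.

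- In §§2–3 we bound $\langle L\rangle_N$ by an *amplitude*. It increases under drilling, and each tetrahedron contributes at most $v_3$ to its growth rate.
- In §4 we show that the growth rate per sheet cannot decrease in towers of slightly drilled cyclic covers. For admissible links, these towers dominate every finite cover.
- In §5 we show that drilled covers can be retriangulated at small cost.
- In §6 we find covers with about $\operatorname{Vol}(L)/v_3$ tetrahedra per sheet.

The operators below are a root-of-unity form of the quantum gluing equations [FK, K1, BB, Di]. Section 6 adapts to triangulations the strategy of [FFM, FLPS].

## 2. Amplitudes

Put $q=e^{2\pi i/N}$ and $\lambda=e^{Nv_3/2\pi}$. We write $a\lesssim b$ if $a\le N^Cb$ for all $N\ge2$, and $a\asymp b$ if also $b\lesssim a$. The constant $C$ may depend on the complexes involved, which never depend on $N$. It is uniform over compact sets of labellings, as defined below.

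### 2.1. Complexes

A *complex* $X$ consists of finitely many oriented tetrahedra, orientation-reversing pairings of some of their faces, and a set of *marked* edges. We require two conditions:

- $X$ is *loopless*: every edge has distinct endpoints.
- Every marked edge is *closed*: all faces containing it are paired.

We also regard $X$ as its dual cell complex. This has a 0-cell for each tetrahedron, a 1-cell for each pairing, and a 2-cell for each marked edge. Cells, cocycles, covers and bundles refer to the dual complex.

*Drilling* means passing to a subcomplex with the same 0-cells. To *detach* a tetrahedron is to delete all cells of positive dimension incident to it.

An *H-triangulation* $T$ of a pair $(W,L)$ is a loopless triangulation of the closed oriented 3-manifold $W$ in which the link $L$ is a subcomplex containing all vertices. Marking the edges not in $L$ gives a complex $X(T)$, which is a deformation retract of $W\setminus L$. We write $|T|$ for the number of tetrahedra.

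A *labelling* $u$ assigns points of $\mathbb{CP}^1$ to the vertices, with different values at the ends of each edge. Cross-ratios give the three pairs of opposite edges of a tetrahedron the usual shapes
$$z,\qquad z'=1/(1-z),\qquad z''=1-1/z.$$
These occur in a fixed cyclic order on each oriented boundary face. The product of the shapes around a closed edge is $1$.

### 2.2. One tetrahedron

To a labelled tetrahedron attach the Hilbert space $\mathbb C^N$. To its edges attach operators $Z,Z',Z''$, each a scalar multiple of a unitary, with $N$th powers $z,z',z''$ and
$$ZZ'=qZ'Z,\quad Z'Z''=qZ''Z',\quad Z''Z=qZZ'',\quad ZZ'Z''=-q.\tag{1}$$
These data are unique up to unitary equivalence. Since $ZZ''=-Z'^{-1}$, and cyclically, the following equations are equivalent:
$$(Z^{-1}+Z'')\psi=\psi,\qquad (Z'^{-1}+Z)\psi=\psi,\qquad (Z''^{-1}+Z')\psi=\psi.\tag{2}$$

We use two realizations on an orthonormal basis $e_k$, $k\in\mathbb Z/N$. In both, $x^N+y^N=1$.

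| | $z$ | $Ze_k$ | $Z'e_k$ | $Z''e_k$ |
|---|---|---|---|---|
| I | $x^{-N}$ | $x^{-1}q^{-k}e_k$ | $-xy^{-1}q^ke_{k-1}$ | $ye_{k+1}$ |
| II | $x^{N}$ | $xq^{-k}e_k$ | $y^{-1}e_{k-1}$ | $-x^{-1}yq^{k+1}e_{k+1}$ |

The solutions of (2) form a line, spanned by
$$\psi^\circ=\sum_{k=0}^{N-1}\frac{y^k}{\prod_{j=1}^k(1-xq^{\pm j})}\,e_k,\tag{3}$$
with sign $+$ in I and $-$ in II. From now on $\psi$ denotes a solution normalized by
$$\|\psi\|=\lambda.$$

Let $\operatorname{Cl}(\theta)=-\int_0^\theta\log|2\sin(t/2)|\,dt$. This function is odd and $2\pi$-periodic. It changes by $O(N^{-1}\log N)$ when $\theta$ changes by $O(1/N)$. The classical volume formula for ideal tetrahedra gives
$$\max\operatorname{Cl}=v_3,\qquad \max_{\theta_1+\theta_2+\theta_3\equiv0}\ \sum_i\operatorname{Cl}(\theta_i)=2v_3.\tag{4}$$

**Lemma 2.1.** *If $\log x=O(1/N)$, then $\|\psi^\circ\|\asymp\lambda$. The component of $\psi$ in an eigenline of $Z$ whose eigenvalue has argument $-\theta$ has norm $\asymp e^{N\operatorname{Cl}(\theta)/2\pi}$.*

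*Proof.* We can always choose the root $x$ with $\log x=O(1/N)$. We have $|y|^k\asymp1$ for $0\le k<N$. Since $x^N$ stays away from $1$, each factor $1-xq^{\pm j}$ has modulus at least a constant times $1/N$. Hence
$$\log|1-xq^{\pm j}|=\log|1-q^j|+O\big(1/\min(j,N-j)\big).$$
Comparing a sum with an integral, as in [DK, §4.1], gives
$$\log|\psi^\circ_k|=\tfrac N{2\pi}\operatorname{Cl}(2\pi k/N)+O(\log N).$$
The eigenvalue on $e_k$ has argument $-2\pi k/N+O(1/N)$. Both claims follow. ∎

### 2.3. The amplitude

Take the tensor product of these spaces over all tetrahedra of $X$. For a closed edge $e$, let $E_e$ be the product of the operators around $e$. Then $E_e^N=1$, so $E_e$ is unitary.

The operators $E_e$ commute. Indeed, two edges of one tetrahedron contribute a commutation factor $q^{\pm1}$ exactly when they lie in a common face. For closed edges this face is paired, and its two sides contribute inverse factors.

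Thus the operators $\Pi_e=\frac1N\sum_{k=0}^{N-1}(q^{-1}E_e)^k$ are commuting orthogonal projections. Define
$$\mathcal A(X,u)=\Big\|\prod_{e\text{ marked}}\Pi_e\ \bigotimes_\Delta\psi_\Delta\Big\|.$$
We omit $u$ when it is understood. The amplitude is multiplicative under disjoint union. Omitting projections cannot decrease the norm, so
$$\mathcal A(X)\le\mathcal A(X')\le\lambda^{t}\tag{5}$$
whenever $X$ has $t$ tetrahedra and $X'$ is obtained from it by drilling. This is our form of the Dehn filling inequality of [DK].

**Lemma 2.2.** *If $u_\tau$, $|\tau|\le\delta$, is a holomorphic family of labellings, then $\mathcal A(X,u_0)\lesssim\max_{|\tau|=\delta}\mathcal A(X,u_\tau)$.*

*Proof.* Use realization I, with $x,y$ holomorphic in $\tau$ and $\log x=O(1/N)$. Each $E_e$ is a holomorphic scalar times a fixed operator. Since $E_e^N=1$, it is constant. Apply the maximum principle to the vector $\prod\Pi_e\bigotimes\psi^\circ_\Delta$ and use Lemma 2.1. ∎

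The estimate is uniform when the family also depends continuously on a compact parameter.

## 3. The Kashaev invariant is bounded by an amplitude

Present $L$ as a closed braid, oriented upwards, with a connected diagram on $S^2$ having $c\ge1$ crossings. Put a bivalent node on every edge of the diagram. Crossings are also called nodes, and the arcs between nodes are *segments*. At a bivalent node, call the incoming half-edge *over* and the outgoing one *under*.

A corner at a node has *type I* if turning counterclockwise through it leads from an over half-edge to an under half-edge. Otherwise it has *type II*.

### 3.1. The triangulation

Give each corner a tetrahedron with vertices $O,U,P_+,P_-$, and glue as follows.

- Corners at one node that are adjacent along an under half-edge are glued along $OUP_+$. Those adjacent along an over half-edge are glued along $OUP_-$.
- The corners at the two ends of a segment, on the same side of it, are glued along their faces $P_+P_-V$, preserving $P_\pm$. At each end, $V$ is $O$ or $U$ according as the segment is over or under there.

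Without bivalent nodes, this is the standard octahedral triangulation [W, Y]. In it, $P_\pm$ lie above and below the diagram, and each component of $L$ is collapsed to a point.

The two tetrahedra at a bivalent node open that point into an edge, along a meridian disc. We therefore obtain a loopless triangulation $T$ of $S^3$. The edges $OU$ at bivalent nodes form $L$, which has two vertices for each crossing.

There is one edge $P_+P_-$ for each region. The edges of the two regions adjacent to the closing arc of the first strand form a meridian $\mu$ of $L$. So $T$ is an H-triangulation of $(S^3,L^+)$, where $L^+=L\cup\mu$.

### 3.2. The state sum

Put $(q)_k=\prod_{j=1}^k(1-q^j)$, and let $[\,\cdot\,]$ denote the residue in $\{0,\dots,N-1\}$. We use Kashaev's $R$-matrix and its inverse in Yokota's form; see [MM, §4] and [O1, §2].

Give a crossing the top labels $i,j$ and bottom labels $g,h$, from left to right. Up to constants of modulus one, its weight is
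$$\frac{Nq^{i-g}}{(q)_{[i-j]}(\bar q)_{[j-h]}(q)_{[h-g-1]}(\bar q)_{[g-i]}}\quad\text{or}\quad
\frac{Nq^{j-h}}{(\bar q)_{[i-j]}(q)_{[j-h]}(\bar q)_{[h-g-1]}(q)_{[g-i]}},$$
according as $ih$ or $jg$ is the under strand. The weight is zero unless the four residues sum to $N-1$. Close all strands except the first, shifting the label by one on each. The result is $\langle L\rangle_N$ times the identity, up to a phase.

We restate this in terms of corners. A *state* $s$ labels the half-edges by residues mod $N$, with equal labels at the two ends of a segment. The exception is one segment on each closing arc other than the first, along which the label increases by $1$.

For a corner, let $k(s)\in\{0,\dots,N-1\}$ be the counterclockwise difference of its two labels, reduced by $1$ if the corner lies directly below a crossing. The sum of these numbers is congruent to

- $-1$ at a crossing;
- $0$ at a bivalent node;
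- $-1$ in every region except the two that define $\mu$.

For the last assertion, the differences telescope. A region between two strands has one corner directly below a crossing, and the closing shifts on its two sides cancel. The region beyond the last strand receives $-1$ from the closing shift.

Put
$$\chi(s)=\prod_{\text{nodes}}q^{\,s(\text{outgoing under})-s(\text{incoming over})}.$$
Then
$$|\langle L\rangle_N|=N^{c-1}\Big|\sum_s\chi(s)\prod_{\text{type I}}\frac1{(q)_{k(s)}}\prod_{\text{type II}}\frac1{(\bar q)_{k(s)}}\Big|.\tag{6}$$
The sum is over the states whose corner numbers vanish at bivalent nodes and sum to $N-1$ at each crossing.

**Proposition 3.1.** *There is a compact set $\mathcal U$ of labellings of $T$, independent of $N$, such that $|\langle L\rangle_N|\lesssim\max_{u\in\mathcal U}\mathcal A(X(T),u)$.*

*Proof.* Put $Z$ on the edges $OU$ and $P_+P_-$. The two types of tetrahedra are mirror images. Orient $T$ so that $P_+U$ and $P_-O$ carry $Z''$ in type I and $Z'$ in type II.

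Choose distinct real numbers $\xi_V$ for the vertices on $L$, and set $u_\tau(V)=e^{\tau\xi_V}$. Label $P_\pm$ by $0,\infty$, in the order that gives type II corners the shape $z=u(O)/u(U)$. For a small $\delta$, these are labellings whenever $0<|\tau|\le\delta$.

Use realization I or II according to type. At all corners of a node take $x=e^{\tau(\xi_O-\xi_U)/N}$ and the same root $y$. Define the linear functional
$$\sigma=\sum_{\text{all states }s}\chi(s)\,e_{k(s)}^*.$$
Its norm is $\lesssim1$. We claim that $\sigma E_e=q\sigma$ for every marked edge $e$.

For a crossing edge or a marked region edge, $E_e$ is diagonal with eigenvalue $q^{-\sum k}$. The factors $x^{\pm1}$ cancel, because their product is an $N$th root of unity that is continuous in $\tau$ and equals $1$ at $\tau=0$. The congruences above prove the claim for these edges.

For the other edges, the table gives
$$
\begin{aligned}
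(Z''_{\rm I}\otimes Z'_{\rm II})\,e_k\otimes e_l&=e_{k+1}\otimes e_{l-1},\\
(Z'_{\rm I}\otimes Z''_{\rm II})\,e_k\otimes e_l&=q^{k+l+1}e_{k-1}\otimes e_{l+1}.
\end{aligned}
$$
Thus the two operators on $P_+U$ beside an under half-edge raise its label by one. The operators on $P_+O$ at a node, taken together, raise all its over labels by one and multiply by $q$. This factor is $q^{\sum k+2}$ at a crossing and $q^{\sum k+1}$ at a bivalent node.

Edges from $P_+$ to $L$ correspond to the arcs $\alpha$ obtained by cutting the diagram at bivalent nodes and undercrossings. Such an arc contains exactly one outgoing under half-edge. If it contains $n$ incoming over half-edges, then
$$E_e\,e_{k(s)}=q^ne_{k(s+1_\alpha)},\qquad \chi(s+1_\alpha)=q^{1-n}\chi(s).$$

Likewise, edges from $P_-$ to $L$ correspond to arcs cut at bivalent nodes and overcrossings. Such an arc contains one incoming over half-edge. If it contains $n$ outgoing under half-edges, the same formulas hold with $s-1_\alpha$ in place of $s+1_\alpha$.

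In both cases $E_e$ permutes the coordinate lines and preserves the set of those coming from states. The claim follows. Hence $\sigma\Pi_e=\sigma$ for each marked edge, and by Lemma 2.1,
$$\big|\sigma\big(\textstyle\bigotimes\psi^\circ\big)\big|\lesssim\mathcal A(X(T),u_\tau)\qquad(|\tau|=\delta).$$

Now put
$$F(\tau)=\sigma\big(\textstyle\bigotimes\psi^\circ\big)\Big/\prod_{\text{crossings}}y^{N-1}.$$
In every term of $F$, each $y$ occurs as a nonnegative power of $y^N=1-x^N$. The denominators in (3) do not vanish when $|\tau(\xi_O-\xi_U)|<2\pi$. So $F$ is holomorphic on $|\tau|\le\delta$.

At $\tau=0$ exactly the terms in (6) survive, so $|\langle L\rangle_N|=N^{c-1}|F(0)|$. On $|\tau|=\delta$ we have $|y|^{N-1}\asymp1$. The maximum principle proves the proposition with $\mathcal U=\{u_\tau:|\tau|=\delta\}$. ∎

## 4. Towers

A *complex $Y$ over $X$ of degree $d$* has $d$ copies of each tetrahedron of $X$. Its face pairings lift those of $X$. The cycle of tetrahedra around each marked edge of $Y$ maps bijectively to the cycle around a marked edge of $X$. Labellings of $X$ pull back to $Y$.

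Each cell of $X$ has at most $d$ lifts. The *loss* of $Y$ is the number of missing cells per sheet:
$$\ell(Y/X)=\#X-\#Y/d,$$
where $\#$ counts cells. For $Y$ over $X'$ over $X$,
$$\ell(Y/X)=\ell(X'/X)+\ell(Y/X')/\deg(X'/X).$$

An integral 1-cocycle $\phi$ on $X$ defines a $\mathbb Z$-cover $X_\phi$, with tetrahedra $(\Delta,j)$ for $j\in\mathbb Z$. Let $X_\phi/m$ be the associated $m$-fold cyclic cover. Let $X_{\phi,n}\subset X_\phi$ be the subcomplex spanned by the levels $0\le j<n$. It is a drilling of $X_\phi/n$, and has loss $O(1/n)$.

**Lemma 4.1.** $\mathcal A(X)^n\lesssim\mathcal A(X_{\phi,n})$.

*Proof.* Write $\mathcal A(X_\phi/m)^2=\langle\Psi,\prod\Pi_e\Psi\rangle$, where $\Psi=\bigotimes\psi_\Delta$. Order the projections by the images of their edges in $X$, and expand each as a sum of powers of $E_e$.

Choose a lift to $X_\phi$ of each marked edge. Collect the exponents of the $j$th translates of these lifts in a vector $\mathbf k_j$. Since $\Psi$ is a product vector, each summand factors over the levels as
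$$\prod_{j\in\mathbb Z/m}f(\mathbf k_{j-b},\dots,\mathbf k_{j+b}).$$
Here $b$ depends only on $X$ and $\phi$, and $f$ does not depend on $m$.

Let $\mathsf M$ be the transfer matrix indexed by strings of $2b$ consecutive vectors. Its size is $s\lesssim1$, and
$$\mathcal A(X_\phi/m)^2=\operatorname{tr}\mathsf M^m\qquad(m\ge1).$$

Drilling $X_\phi/nj$ gives $j$ disjoint copies of $X_{\phi,n}$. By (5), the spectral radius $\varrho$ of $\mathsf M$ therefore satisfies
$$\varrho^n=\limsup_{j\to\infty}|\operatorname{tr}\mathsf M^{nj}|^{1/j}\le\mathcal A(X_{\phi,n})^2.$$
Finally, $\mathcal A(X)^2=\operatorname{tr}\mathsf M\le s\varrho$. ∎

A *tower* over $X$ is obtained by finitely many steps, each either a drilling or a cover of the form $X'_\phi/m\to X'$.

**Lemma 4.2.** *If $X'$ is a tower over $X$, there are complexes $Y$ over $X'$ of arbitrarily small loss such that $\mathcal A(X)^{\deg(Y/X)}\lesssim\mathcal A(Y)$.*

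*Proof.* Induct on the number of steps. Suppose $Y$ works for $X'$. If the next step is a drilling, take its preimage in $Y$ and use (5).

If the next step is $X'_\phi/m$, pull $\phi$ back to $Y$ and take $Y_{\phi,mn}$. This lies over $X'_\phi/m$, and its loss tends to $m\,\ell(Y/X')$ as $n\to\infty$. Lemma 4.1 gives the inequality. ∎

For a prime $p$, a *$p$-tower* over a space is a finite composition of $\mathbb Z/p$-covers, possibly disconnected, each defined by an integral cohomology class. Pullbacks and fiber products of $p$-towers are $p$-towers.

Let $Q$ be a finite group. Given a section of a principal $Q$-bundle over the vertices of a cell complex, call a 1-cell *bad* if the section does not extend over it.

**Lemma 4.3.** *Suppose a principal $Q$-bundle on a finite cell complex $K$ is pulled back from a finite graph $G$. For every $\delta>0$ there is a $p$-tower over $G$, of some degree $d$, such that the induced cover of $K$ has a section with at most $\delta d$ bad 1-cells.*

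*Proof.* First let $K=G$, and choose a section $s$. Transport along an oriented edge $e$ from $v$ to $w$ takes $s(v)$ to $s(w)g_e$. Let $g$ be the most frequent nontrivial value of $g_e$. Let $\phi$ be the indicator of the edges with $g_e=g$.

On $G_\phi/p$ use the section $s(v)g^j$ at $(v,j)$, for $0\le j<p$. Lifts of good edges are good. So are $p-1$ of the $p$ lifts of each edge with $g_e=g$. The number of bad edges per sheet is thus multiplied by at most $1-1/(2|Q|)$. Now iterate.

In general, make the map $K\to G$ cellular. Edges of $K$ map to paths of bounded length, and each edge in a cover of $G$ lies on boundedly many lifts of these paths. So the pulled-back section works. ∎

Call a complex over $X(T)$ *open* if none of its edges over link edges is closed.

**Proposition 4.4.** *Let $L$ be admissible, and let $X=X(T)$ be as in §3. Given a finite cover $\widehat X\to X$ and $\eta>0$, there is an open complex $Y$ over $X$, of some degree $d$, such that:*

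1. *$\ell(Y/X)<\eta$;*
2. *the pullback of $\widehat X$ to $Y$ is a trivial cover;*
3. *$\mathcal A(X)^d\lesssim\mathcal A(Y)$.*

*Proof.* The link $L^+$ is admissible: take the boundary connected sum of the Seifert surface with a Hopf band. The infinite cyclic cover of its exterior is then a chain of handlebodies $H_j$, glued along copies of this surface. The cover $\widehat X$ is associated with a principal bundle $P$ on the exterior, with finite structure group. We build a tower that trivializes $P$, making the loss at each step as small as we wish.

*Step 1.* Let $\phi$ represent total linking number with $L^+$, and put $X_1=X_{\phi,n}$ with $n$ large. Then $X_1$ lies in a finite union $M=H_a\cup\dots\cup H_b$. Meridians have nonzero linking number, so every complex over $X_1$ is open.

*Step 2.* Choose a prime $p$ not dividing the determinant of the Seifert matrix. Both inclusions of the surface in each $H_j$ are $\mathbb F_p$-homology equivalences. By excision, $H_*(M,H_j;\mathbb F_p)=0$.

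We claim that every $p$-tower over $H_j$ extends to one over $M$. Its first $\mathbb Z/p$-cover extends, because restriction on $H^1(\,\cdot\,;\mathbb F_p)$ is an isomorphism. The extended class is integral, because $H^2(M;\mathbb F_p)=0$ implies that $H^2(M;\mathbb Z)$ has no $p$-torsion. The covering pair is again $\mathbb F_p$-acyclic, because $\mathbb F_p[\mathbb Z/p]$ is filtered by trivial modules. The claim follows by induction.

*Step 3.* Subdivide $X_1$ so that each $X_1\cap H_j$ is a subcomplex. Since $H_j$ is homotopy equivalent to a graph, Lemma 4.3 applies to $X_1\cap H_j$. Extend the resulting $p$-towers to $M$, take their fiber product, and restrict it to $X_1$. Call this cover $X_2$.

Above each $H_j$ we now have a section with arbitrarily few bad edges per sheet. Delete every open cell of $X_2$ that contains the interior of a bad edge of the subdivision. Also delete the 2-cells incident to deleted 1-cells. We obtain a drilling $X_3$ of small loss, and $P$ is trivial on the part of $X_3$ above each $H_j$.

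*Step 4.* Only consecutive parts meet. Hence $P|X_3$ is pulled back from a graph. Its vertices are the components of the parts, and its edges are the components of their intersections. Apply Lemma 4.3 again, and delete the bad 1-cells and their incident 2-cells.

This gives a tower of small loss on which $P$ is trivial. Lemma 4.2 now provides $Y$. ∎

## 5. Changing the triangulation

Any two H-triangulations of a closed connected oriented 3-manifold with a given nonempty link are related, through H-triangulations, by the following moves and their inverses. This is [BB, Proposition 4.23], in the form stated in [GPT].

- The *2–3 move*, whose new edge is not in the link.
- The *bubble move*. Open a face $abc$, where $ab$ is a link edge. Insert two tetrahedra $\Delta^\pm$ with vertices $abcv$, glued along their three faces at the new vertex $v$. Replace the link edge $ab$ by $av\cup vb$.

**Lemma 5.1.** *Suppose labelled complexes $X_2,X_3$ differ by a 2–3 move. Suppose the central edge of $X_3$ is marked and all other markings agree. Then $\mathcal A(X_2)\asymp\mathcal A(X_3)$.*

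*Proof.* Let $E=Z_1Z_2Z_3$ be the central edge operator and $\Pi$ its projection. Put $\Psi=\psi_1\otimes\psi_2\otimes\psi_3$.

The three tetrahedra contribute $Z_i$ to the equatorial edges. To the edges at the two apexes they contribute
$$A_i=Z'_{i+1}Z''_{i+2},\qquad B_i=Z''_{i+1}Z'_{i+2}.$$
By (1), these operators commute with $E$, and every $A_i$ commutes with every $B_j$.

On the image of $\Pi$, where $E=q$, the identities $Z'Z''=-qZ^{-1}$ and $Z''Z'=-Z^{-1}$ give
$$A_iB_i=Z_i,\qquad A_3A_2A_1=B_1B_2B_3=-q.$$
So $(A_3,A_2,A_1)$ and $(B_1,B_2,B_3)$ satisfy (1). Their $N$th powers are the shapes of the two tetrahedra of $X_2$. The image of $\Pi$ has dimension $N^2$. It is therefore unitarily identified with the space of those two tetrahedra, compatibly with all edge operators.

Using (2) and $Z''^{-1}=-Z'Z$, we compute
$$
\begin{aligned}
(B_2^{-1}+B_1-1)\Psi&=\big(Z_3''^{-1}(1-Z_1)+Z_3'(1-Z_2^{-1})-1\big)\Psi\\
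&=Z_3'Z_2^{-1}(E-1)\Psi\\
&=(q^{-1}E-1)Z_3'Z_2^{-1}\Psi.
\end{aligned}
$$
This vector is killed by $\Pi$. Exchanging the indices 1 and 2 gives the same conclusion for $A_1^{-1}+A_2-1$. Hence $\Pi\Psi$ is a scalar multiple of the vector $\psi\otimes\psi$ of the two tetrahedra.

To estimate the scalar, expand $\Pi\Psi$ in the joint eigenbasis of the $Z_i$. Lemma 2.1 and (4) give $\|\Pi\Psi\|\asymp\lambda^2=\|\psi\otimes\psi\|$. ∎

A *lune* is a pair of tetrahedra around a marked edge of degree two. Write $E=Z_1Z_2$ for that edge, and put $\omega=\Pi(\psi_1\otimes\psi_2)$. The lune contributes $Z_1$ and $Z_2$ to the two opposite edges. It contributes $A=Z_1'Z_2''$ or $B=Z_1''Z_2'$ to each of the four side edges.

**Lemma 5.2.** *We have $\|\omega\|\asymp1$ and $A\omega=B\omega=\omega$. Also $\langle\omega,Z_i^k\omega\rangle=0$ for $0<k<N$.*

*Proof.* The norm estimate follows from Lemma 2.1, since $\operatorname{Cl}$ is odd. By (2),
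$$(A-1)\psi_1\otimes\psi_2=(q^{-1}E-1)Z_1'Z_2^{-1}\,\psi_1\otimes\psi_2.$$
Thus $A\omega=\omega$. Also $AB=1$ on the image of $\Pi$. The last assertion holds because $A$ is unitary, fixes $\omega$, and commutes with $Z_i$ up to $q^{\pm1}$. ∎

**Proposition 5.3.** *Let $T_1,T_2$ be H-triangulations related by one move, in either direction. There is a constant $C$, depending only on $T_1,T_2$, with the following property. For every open $Y_1$ over $X(T_1)$ of degree $d$ and loss at most $\eta$, there is an open $Y_2$ over $X(T_2)$ of degree $d$ and loss at most $C\eta$ such that*
$$\mathcal A(Y_1)\lesssim\lambda^{C\eta d}\mathcal A(Y_2).$$
*This holds for all labellings of $T_1,T_2$ that agree on common vertices.*

*Proof.* By (5), we may detach $O(\eta d)$ tetrahedra. We may also add or remove $O(\eta d)$ isolated tetrahedra, since each contributes a factor $\lambda$. We use this freedom to keep the degree equal to $d$.

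*The 2–3 move and its inverse.* The bipyramid, with its internal pairings and marking, has $d-O(\eta d)$ complete lifts. Detach the other tetrahedra above it. Perform the move in each complete lift and apply Lemma 5.1. Openness is preserved.

*The bubble move.* Insert a lune, with central edge $cv$, into every paired face of $Y_1$ over $abc$.

Since $Y_1$ is open, the tetrahedra around an edge over $ab$ form a row with two ends. There are $O(\eta d)$ such rows. Between consecutive lunes in a row lies one copy of each tetrahedron of $T_1$ around $ab$. Pair the two faces $abv$ at the ends of this stretch, and mark the resulting closed edge over $ab$.

Up to isolated tetrahedra, this defines $Y_2$. Its loss is $O(\eta)$. It is open because the edges over $av$ and $bv$ run along the rows.

Apply the projections at the edges $cv$, so that each lune carries a vector $\omega$. By Lemma 5.2, the old marked edges then act exactly as in $Y_1$.

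Expand the new projections over $ab$ in $\mathcal A(Y_2)^2$, with exponents $k_1,k_2,\dots$ along each row. The first lune contributes $\langle\omega,Z_i^{k_1}\omega\rangle$, which forces $k_1=0$. The second then forces $k_2=0$, and so on. If there are $h$ new marked edges over $ab$, we get
$$\mathcal A(Y_2)^2=N^{-h}\mathcal A(Y_1)^2\prod_{\text{lunes}}\|\omega\|^2\asymp\mathcal A(Y_1)^2,\tag{7}$$
before isolated tetrahedra are added.

*The inverse bubble move.* First detach every tetrahedron over the star of $ab$ whose edge over $ab$ is unmarked. Then detach every lift of $\Delta^\pm$ whose edge over $cv$ is now unmarked. This affects $O(\eta d)$ tetrahedra.

Each remaining lift of $\Delta^\pm$ belongs to a lune, both of whose faces $abc$ are paired. Remove these lunes and pair the faces that they separated. No closed edge over $ab$ arises, since it would have given a closed edge over $av$ before the removal. So the new complex is open.

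The bubble construction applied to it recovers the drilled complex, up to isolated tetrahedra. Thus (7) applies. ∎

## 6. Economical triangulations of covers

**Proposition 6.1.** *Let $L$ be hyperbolic and $\varepsilon>0$. There is a finite cover $\widehat W\to S^3$, branched over $L$ and possibly disconnected, with the following property. If its degree is $D$ and $\widehat L^+$ is the preimage of $L^+$, then $(\widehat W,\widehat L^+)$ has an H-triangulation $T_*$ with*
$$|T_*|\le D\big(\operatorname{Vol}(L)/v_3+\varepsilon\big).$$

We use *vertex splitting*. Given a simple cycle $\gamma$ in the vertex link $\operatorname{lk}(v)$, cut along the cone $v*\gamma$ and insert the join $[v',v'']*\gamma$. This adds one tetrahedron per edge of $\gamma$.

If $\operatorname{lk}(v)$ is a sphere, the manifold is unchanged. If it is a torus, splitting along three disjoint parallel essential cycles performs Dehn filling along their slope. Both operations preserve the property of being a simplicial complex.

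For an integer $r\ge1$, call a tetrahedron *thin* if its ball of radius $r$ in the dual graph has fewer than $r^2$ vertices. For a triangulation $K$, let $b_r(K)$ be the number of vertices plus the number of thin tetrahedra.

**Lemma 6.2.** *There is an absolute constant $C_0$ with the following property. Let $K$ be a loopless triangulation of a closed oriented 3-manifold, and let $J$ be a link in its 1-skeleton that meets every component. Then the pair has an H-triangulation with at most*
$$|K|+C_0\big(|K|/r+r\,b_r(K)\big)$$
*tetrahedra.*

*Proof.* Assume $K$ is connected. Choose a maximal set of tetrahedra with pairwise dual distances greater than $2r$. It has at most $|K|/r^2+b_r(K)$ elements, which can be connected in a tree pattern by paths of length at most $4r+1$.

Add paths of length at most $2r$ to reach every vertex of $K$ and an edge of $J$. We obtain a subtree $\mathcal B$ of the dual graph, of size $O(|K|/r+r\,b_r(K))$. Its tetrahedra contain all vertices, and its root contains an edge of $J$.

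Subdivide each face dual to an edge of $\mathcal B$ using two interior vertices joined by an edge, called its *gate*. Replace each tetrahedron of $\mathcal B$ by the cone on its boundary.

We process these tetrahedra outwards from the root. On arrival at one of them, an edge of its boundary lies in $J$. Push that edge across a triangle, so that $J$ passes through the cone point.

Suppose a boundary vertex $v$ is not yet on $J$. Choose an adjacent interior vertex $o$, and let $b,b'$ be the neighbors of $o$ along $J$. The simplicial sphere $\operatorname{lk}(o)$ contains a simple cycle through $b$ and $v$. Split $o$ along it into $o',o''$, with $o''$ adjacent to $b'$. Replace the path $b,o,b'$ by
$$b,\ o',\ v,\ o'',\ b'.$$
The triangles $o'vo''$ and $bo'o''$ show that the link type is unchanged. All interior vertices remain on $J$.

For an outgoing gate $vv'$, do this with an interior vertex $o$ that spans a triangle with the gate. One further push across a triangle puts $vv'$ into $J$.

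At most eight splittings in each tetrahedron put all its vertices and outgoing gates into $J$. The cost per tetrahedron of $\mathcal B$ is therefore bounded. ∎

**Lemma 6.3.** *Fix $r$. There are closed oriented hyperbolic manifolds $W_0$ with simplicial triangulations $T_0$ for which $v_3|T_0|/\operatorname{Vol}(W_0)$ is arbitrarily close to $1$ and $b_r(T_0)/|T_0|$ is arbitrarily small.*

*Proof.* Let $\mathcal O=\mathbb Z[e^{\pi i/3}]$. The group $PGL_2(\mathcal O)$ preserves a tessellation of $\mathbb H^3$ by regular ideal tetrahedra. Its edges correspond to bases of $\mathcal O^2$, up to order and units.

Take the quotient by the matrices congruent to the identity mod $m$, with $m$ large. This is a manifold made of $t$ regular ideal tetrahedra, say. Each vertex link is the simplicial torus $\mathbb C/m\mathcal O$, with $2m^2$ triangles. So there are $2t/m^2$ cusps.

The triangulation is simplicial. It has no loops, since a basis remains a basis mod $m$. It has no double edges, since two bases congruent mod $m$ differ by a matrix congruent to the identity. Higher simplices are then determined by their vertices, because the vertex links are simplicial.

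Fill the cusps one at a time, splitting along three disjoint parallel lines of length $m$. Earlier splittings replace some vertices of a cusp torus by edges, so the cycles used have length at most $2m$. The resulting triangulation $T_0$ has $6t/m^2$ vertices and at most $t+12t/m$ tetrahedra.

The filling slopes have length $m$ on horocusps with disjoint interiors. By [FKP, Theorem 1.1], the filled manifold is hyperbolic, with volume at least $(1-(2\pi/m)^2)^{3/2}tv_3$.

Before filling, no tetrahedron is thin when $m\gg r$. Indeed, a ball of radius $r$ in the hexagonal graph has at least $r^2$ vertices. Filling disturbs only $O(t/m)$ dual edges. Hence $b_r(T_0)=O_r(t/m)$. ∎

We need the following form of Kechris's property MD. It follows from [BT] and virtual fibering [A]; see also [FLPS, §3].

> **(MD)** Let $\Gamma$ be the fundamental group of a closed hyperbolic 3-manifold, and let $F$ be a finite set. Every $\Gamma$-invariant probability measure on $F^\Gamma$ is a weak limit of invariant probability measures with finite support.

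*Proof of Proposition 6.1.* Fix $r$ and a pair $(W_0,T_0)$ from Lemma 6.3.

*Step 1: a fine model.* Fix $\rho>0$ much smaller than both $1$ and the injectivity radius of $W_0$. A *net* is a set whose points are more than $\rho$ apart and whose open $2\rho$-balls cover the manifold.

When $\rho$ is much smaller than the injectivity radius, a generic net has a simplicial Delaunay triangulation with bounded vertex degrees. The star of a vertex is determined by the net within distance $4\rho$, and is stable under small perturbations.

Choose a generic net $S_0\subset W_0$, with Delaunay triangulation $K_0$. By Pachner's theorem, we can fix a sequence of bistellar moves from $K_0$ to $T_0$ through simplicial triangulations. Below, $C$ denotes constants depending only on these choices and on $r$. Let $\eta>0$.

*Step 2: copying the model into a cover.* Let $O_n$ be the orbifold $S^3$ with cone angle $2\pi/n$ along $L$. By Thurston's Dehn surgery theorem, it is hyperbolic for large $n$. As $n\to\infty$, its volume tends to $\operatorname{Vol}(L)$, its singular length tends to zero, and the tube radius of its singular locus tends to infinity.

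Fix a large $n$, and choose a finite manifold cover $W=\Gamma\backslash\mathbb H^3$ of $O_n$ with injectivity radius greater than $3$.

Lift $S_0$ to $\mathbb H^3$, and color each point by its image in $S_0$. Translate this colored set by a Haar-random element of $PSL_2(\mathbb C)/\pi_1W_0$. The resulting random set is isometry-invariant, and each color has density $1/\operatorname{Vol}(W_0)$.

Round its points, measurably and $\Gamma$-equivariantly, to the preimage of a very dense finite subset of $W$. Choose the rounding so fine that the net inequalities and the Delaunay triangulation are preserved. We obtain an invariant measure as in (MD).

Approximate it by a finitely supported invariant measure with rational weights. Such a measure is the same as a finite cover $\widehat W\to W$, possibly disconnected, with a colored finite subset $S'$. Put $V=\operatorname{Vol}(\widehat W)$, and let $\widehat L$ be the preimage of $L$.

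Call a point *good* if it is at distance greater than $1$ from $\widehat L$, and $S'$ agrees on its unit ball with a rounded copy of the model. For large $n$ and a sufficiently close approximation:

- the 1-neighborhood of the set of points that are not good has volume at most $\eta V$;
- each color occurs at most $h=(1+\eta)V/\operatorname{Vol}(W_0)$ times.

Keep the good points of $S'$. Add points along the geodesic link $\widehat L$, with spacings between $\rho$ and $1.2\rho$. Complete this set to a net by repeatedly adding a point at distance at least $2\rho$ from all previous points. Then perturb it to be generic.

In the resulting Delaunay triangulation, $\widehat L$ is a subcomplex up to isotopy. This is because the ball whose diameter joins two consecutive link points contains no other net point.

Declare a vertex *regular* if its ball of radius $1/2$ consists of good points. The colors identify its star with a star in $K_0$. At most $C\eta V$ vertices are irregular.

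*Step 3: copying the moves.* Perform each model move on all lifts of its supporting ball whose vertices are all regular. These lifts are disjoint and avoid $\widehat L$. A new vertex receives the corresponding new color and is regular.

Suppose a regular vertex has a color in the supporting ball, but lies in no such lift. It is then within bounded combinatorial distance of an irregular vertex. Declare it irregular.

After each move, the colors still identify the stars of regular vertices with model stars. Each color has at most $h$ regular vertices. The vertex degrees and the number of irregular vertices increase by bounded factors. At the end we have a loopless triangulation $K$ with
$$|K|\le h|T_0|+C\eta V,\qquad b_r(K)\le h\,b_r(T_0)+C\eta V.\tag{8}$$
For the second inequality, a dual ball involving only regular vertices maps onto the corresponding ball of $T_0$.

*Step 4: the link.* The degree of $\widehat W\to S^3$ is $D=V/\operatorname{Vol}(O_n)$. The preimage of $\mu$ consists of $D/n$ meridians of $\widehat L$, and we may assume $D/n\le\eta V$.

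To include one meridian in the 1-skeleton, push an edge of the relevant component into an adjacent tetrahedron. Retriangulate the interior of that tetrahedron in a fixed way that contains the pushed arc and its meridian. Doing this for all the meridians preserves (8), with a larger $C$.

Lemma 6.2 now gives an H-triangulation $T_*$ with
$$\frac{|T_*|}{V}\le(1+\eta)\,\frac{(1+C_0/r)|T_0|+C_0r\,b_r(T_0)}{\operatorname{Vol}(W_0)}+C\eta.$$
Choose first $r$, then $(W_0,T_0)$, then $\eta$, and finally $n$. The right side becomes arbitrarily close to $1/v_3$, and $V/D$ arbitrarily close to $\operatorname{Vol}(L)$. ∎

*Proof of Theorem B.* Pass to an oriented cover with injectivity radius greater than $3$, and apply Steps 1–3 with no link. By (8), some component of $\widehat W$ has at most $1/v_3+\varepsilon$ tetrahedra per unit volume. The opposite inequality is the standard straightening bound [FFM]. ∎

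## 7. Proof of Theorem A

Let $T$ and $\mathcal U$ be as in §3, and put $X=X(T)$. After a fixed Möbius transformation, all labellings in $\mathcal U$ take values in $\mathbb C$.

Fix $\varepsilon>0$, and take $\widehat W$, $D$ and $T_*$ from Proposition 6.1. The lift $\widehat T$ of $T$ is another H-triangulation of $(\widehat W,\widehat L^+)$. Its complex $\widehat X=X(\widehat T)$ is a $D$-fold cover of $X$. Fix a sequence of 2–3 and bubble moves and their inverses from $\widehat T$ to $T_*$, treating each component separately.

Let $\eta>0$, and take $Y$, of degree $d$, from Proposition 4.4. The pullback $\widehat Y=Y\times_X\widehat X$ is an open complex over $\widehat X$, of degree $d$ and loss less than $D\eta$. It consists of $D$ disjoint copies of $Y$. Hence, for $u\in\mathcal U$,
$$\mathcal A(X,u)^{dD}\lesssim\mathcal A(\widehat Y,u).\tag{9}$$

The moves may join vertices of $\widehat T$ that have the same label, so we first perturb $u$. Choose an injective complex-valued function $\xi$ on the vertices of $\widehat T$. For a small $\delta$, independent of $u\in\mathcal U$, the function $u+\tau\xi$ is a labelling when $|\tau|\le\delta$ and is injective when $|\tau|=\delta$. By Lemma 2.2,
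$$\mathcal A(\widehat Y,u)\lesssim\max_{|\tau|=\delta}\mathcal A(\widehat Y,u+\tau\xi).\tag{10}$$

Give the vertices created by the moves distinct fixed labels, outside a disc containing all these values. Apply Proposition 5.3 along the sequence. The last complex has $d|T_*|$ tetrahedra, so (5) gives
$$\mathcal A(\widehat Y,u+\tau\xi)\lesssim\lambda^{d(|T_*|+C\eta)}\qquad(|\tau|=\delta).\tag{11}$$
Here $C$ depends on $D$ and on the sequence of moves, but not on $\eta$ or $d$.

Combining Proposition 3.1 with (9)–(11), we obtain
$$\limsup_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|\le\frac{v_3(|T_*|+C\eta)}{D}\le\operatorname{Vol}(L)+v_3\varepsilon+\frac{v_3C\eta}{D}.$$
Let $\eta\to0$, and then $\varepsilon\to0$. ∎
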